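# A local Ray–Knight theorem for fractional Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L_t(x)$ be the local time of a $d$-dimensional fractional Brownian motion with Hurst index $H<1/d$, and let $s=(1-Hd)/(2H)$. We couple $L$ with a Gaussian field $Z(\ell,x)$, Brownian in $\ell$ and fractional of index $s$ in $x$, so that almost surely, simultaneously for all $t\le 1$ and all $x$,
$$L_t(x+h)=Z(L_t(x),x+h)+\text{polynomial in }h+O(|h|^{s+\delta}).$$
This is a local form of the Ray–Knight equation for a process that, for $H\neq1/2$, is neither Markov nor a semimartingale. It gives the exact modulus of continuity, the law of the iterated logarithm and the power variations of $L$ in space, with explicit constants. It also gives the expansion of additive functionals down to their Gaussian fluctuation, for every $H<1/d$. The results hold for sub-fractional and bifractional Brownian motion as well.

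## 1. Introduction

Throughout, $d\ge1$, $0<H<1/d$, and
$$s=\frac{1-Hd}{2H},\qquad m=\lfloor s\rfloor+1,\qquad \kappa=2\int_0^\infty e^{-u^{2H}/2}\,du=2^{1+\frac1{2H}}\,\Gamma\Big(1+\frac1{2H}\Big).$$
Thus $1/H=2s+d$. We write $\hat f(\xi)=\int e^{-\mathrm i\xi\cdot x}f(dx)$.

### 1.1 Previous results

If $X$ has local time $L$, then
$$\varepsilon^{-d}\int_0^tf\Big(\frac{X_r-x}{\varepsilon}\Big)dr=\int L_t(x+\varepsilon y)f(y)\,dy .\tag{1.1}$$
Limit theorems for additive functionals therefore describe the fine structure of $L$ in the space variable.

For Brownian motion this structure is given by the Ray–Knight theorems [23, 17]. In the form proved in [1], at suitable stopping times,
$$d_xL(x)=2\,\mathcal W\big([0,L(x)],dx\big)+\text{drift},\tag{1.2}$$
where $\mathcal W$ is a white noise. The exact spatial moduli of continuity [20, 23], the quadratic variation [5] and approximations by a Brownian sheet [25, 7] are classical. Exact moduli are also known for many Lévy processes and symmetric Markov processes [2, 18]. These results rely on the Markov or semimartingale property.

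For fractional Brownian motion (fBm) with $H\ne1/2$, the best results known to us are the following.

* **Regularity.** In space, $L$ is Hölder continuous of every order below $\min(s,1)$ and has derivatives of all orders below $s$ [4, 9, 12, 16]. Sharp laws are known in the time variable [24, 6].
* **Limits in law at one level.** Hu, Nualart and Xu [13] and Nualart and Xu [22] proved mixed Gaussian limits for (1.1) when $x=0$, $\int f=0$ and $s<1$. Jaramillo, Nourdin, Nualart and Peccati [15] treated general $f$ and $x$ for $d=1$. They obtained mixed Gaussian limits for $H\ge1/3$, and a derivative of local time as the leading correction for $H<1/3$. Hong, Liu and Xu [11] proved functional versions in all dimensions for a class of self-similar Gaussian processes. Their mixed Gaussian limits cover $s\le1$, and $s\le2$ if $\int yf(y)\,dy=0$. Hong [10] proved analogues for derivatives of local time.

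We prove a pathwise analogue of (1.2) that holds at all levels and scales at once.

### 1.2 Setting

Let $X$ be a continuous centred Gaussian process on $[0,1]$ of the form
$$X_t=Y_t+\int_0^tK(t,r)\,dW_r .$$
Here $W$ is a $d$-dimensional $(\mathcal F_t)$-Brownian motion, $K$ is a deterministic scalar Borel kernel, and $Y$ is an $\mathcal F_0$-measurable centred Gaussian process with i.i.d. coordinates. Write $E_r,\operatorname{Var}_r,\operatorname{Cov}_r$ for conditioning on $\mathcal F_r$. We assume that for some $c,C,\theta>0$ and all $0\le a\le r<t\le1$,
$$\operatorname{Var}_rX^1_t\ge c(t-r)^{2H},\qquad |K(t,r)|\le C(t-r)^{H-1/2}(t/r)^{1/2},\tag{A1}$$
$$\big|E(X^1_t-X^1_r)^2-(t-r)^{2H}\big|+E\big(E_a[X^1_t-X^1_r]\big)^2\le C(t-r)^{2H}\Big(\frac{t-r}{t-a}\Big)^{\theta}.\tag{A2}$$

For fBm, use the Mandelbrot–Van Ness representation, in which $K(t,r)=c_H(t-r)^{H-1/2}$. Then (A1) is clear and the first term in (A2) vanishes. With $u=t-r$, the second term equals
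$$c_H^2\int_{r-a}^\infty\big((w+u)^{H-1/2}-w^{H-1/2}\big)^2dw\le C\min\{u^{2H},\,u^2(r-a)^{2H-2}\}.$$
So (A2) holds with $\theta=2-2H$. Section 8 verifies the assumptions for sub-fractional and normalized bifractional Brownian motion, the other examples in [11]. For these self-similar processes, scaling replaces $[0,1]$ by any $[0,T]$.

A **fractional sheet** is a continuous centred Gaussian field $Z(\ell,x)$, $\ell\ge0$, $x\in\mathbb R^d$, such that
$$E\Big[\int Z(\ell_1,x)f_1(dx)\int Z(\ell_2,x)f_2(dx)\Big]=(\ell_1\wedge\ell_2)\frac{\kappa}{(2\pi)^d}\int\hat f_1\overline{\hat f_2}\,|\xi|^{-1/H}d\xi\tag{1.3}$$
for all finitely supported signed measures $f_1,f_2$ that annihilate polynomials of degree less than $m$.

Let $\Delta_h^mF(x)=\sum_{i=0}^m(-1)^{m-i}\binom miF(x+ih)$. Then $\Delta^m_hZ(\ell,x)$ has variance $\sigma^2\ell|h|^{2s}$, where
$$\sigma^2=\frac{\kappa}{(2\pi)^d}\int|e^{\mathrm i\xi_1}-1|^{2m}|\xi|^{-1/H}d\xi .$$

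### 1.3 Results

**Theorem 1 (local Ray–Knight theorem).** *Assume (A1) and (A2). There are $\delta=\delta(H,d,\theta)>0$ and, on an extension of the probability space, a fractional sheet $Z$ with the following property. Almost surely, for every $R$ there is $C<\infty$ such that*
$$\big|L_t(x+h)-Z(L_t(x),x+h)-P_{t,x}(h)\big|\le C|h|^{s+\delta}$$
*for all $t\in[0,1]$, $|x|\le R$ and $|h|\le1$. Here $P_{t,x}$ is a polynomial of degree less than $m$ whose coefficients are bounded by $C$.*

For $s<1$ this reads
$$L_t(x+h)-L_t(x)=Z(L_t(x),x+h)-Z(L_t(x),x)+O(|h|^{s+\delta}).$$
This is the local form of (1.2), with the noise made fractional of index $s$ in space. The sheet is not independent of $X$. Unlike the classical theorem, Theorem 1 does not identify the exact law of $L$. Its error is, however, small enough to give the sharp local laws.

**Theorem 2.** *Assume (A1) and (A2), and let $\mathcal N$ be standard normal.*

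*(a) Almost surely, for all $t\le1$ and all closed cubes $\mathcal C$ with nonempty interior,*
$$\lim_{\varepsilon\to0}\ \sup_{x\in\mathcal C,\ |h|\le\varepsilon}\frac{|\Delta^m_hL_t(x)|}{\varepsilon^s\sqrt{2d\log(1/\varepsilon)}}=\sigma\max_{x\in\mathcal C}\sqrt{L_t(x)}.$$

*(b) For each $x$, almost surely, for all $t\le1$,*
$$\limsup_{h\to0}\frac{|\Delta^m_hL_t(x)|}{|h|^s\sqrt{2\log\log(1/|h|)}}=\sigma\sqrt{L_t(x)}.$$

*(c) For each $p>0$, almost surely, for all $t\le1$,*
$$\lim_{n\to\infty}2^{n(ps-d)}\sum_{x\in2^{-n}\mathbb Z^d}\big|\Delta^m_{2^{-n}e_1}L_t(x)\big|^p=\sigma^pE|\mathcal N|^p\int L_t(x)^{p/2}dx .$$

*(d) Almost surely, for every $(t,x)$ with $L_t(x)>0$, no polynomial $P$ satisfies $L_t(x+h)-P(h)=o(|h|^s)$ as $h\to0$.*

For example, let $d=1$ and $H>1/3$. Then $m=1$ and $\sigma^2=\kappa/(\Gamma(1/H)\sin\pi s)$. By (c), $L_t$ has finite nonzero dyadic variation of order $2H/(1-H)$ for $t>0$. At $H=1/2$ we get $\sigma=2$ and recover the Brownian theorems. By (d), for $d=1$ the local time is nowhere differentiable on $\{L_t>0\}$ whenever $H\ge1/3$, including the critical value.

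To our knowledge, Theorems 1 and 2 are new for every $H\neq1/2$.

For the last result, let $f$ be a signed measure with $\int(1+|y|^s)\,|f|(dy)<\infty$. Fix $x$, and put
$$A_\varepsilon(t)=\int L_t(x+\varepsilon y)f(dy)-\sum_{|\alpha|<s}\frac{\varepsilon^{|\alpha|}}{\alpha!}\,\partial^\alpha L_t(x)\int y^\alpha f(dy),$$
$$F_f(\xi)=\int\Big(e^{\mathrm i\xi\cdot y}-\sum_{0\le k<s}\frac{(\mathrm i\xi\cdot y)^k}{k!}\Big)f(dy).$$

**Theorem 3.** *Assume (A1) and (A2). In each case below, as $\varepsilon\to0$, the process $A_\varepsilon/r_\varepsilon$ converges stably in $C[0,1]$ to $(\sigma_fB(L_t(x)))_{t\le1}$, where $B$ is a Brownian motion independent of $X$.*

*(i) Suppose $s\notin\mathbb N$. Alternatively, suppose $s\in\mathbb N$, the moments of $f$ of order $s$ vanish, and $\int|y|^{s'}|f|(dy)<\infty$ for some $s'>s$. Then*
$$r_\varepsilon=\varepsilon^s,\qquad\sigma_f^2=\frac{\kappa}{(2\pi)^d}\int|F_f(\xi)|^2|\xi|^{-1/H}d\xi .$$

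*(ii) Suppose $s\in\mathbb N$. Then*
$$r_\varepsilon=\varepsilon^s\sqrt{\log(1/\varepsilon)},\qquad\sigma_f^2=\frac{\kappa}{(2\pi)^d}\int_{S^{d-1}}\Big(\int\frac{(\omega\cdot y)^s}{s!}f(dy)\Big)^2d\omega .$$

For the examples above, this recovers the scalar central limit theorems of [13, 22, 15, 11], with $\varepsilon=n^{-H}$. It covers every $H<1/d$, including all the critical values $H=1/(d+2k)$, $k\ge1$.

Almost sure statements and stable convergence survive an absolutely continuous change of measure. Hence Theorems 2 and 3 also hold for fBm with any drift to which Girsanov's theorem applies.

### 1.4 Method

We expand $L$ in wavelets. Each coefficient is close to a martingale, and these martingales are nearly orthogonal, with brackets close to the local time. The main estimate, Proposition 6, controls the brackets between all scales well enough to bound the infinite bracket matrix in operator norm. This allows us to couple all the martingales at once with independent Brownian motions.

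We borrow several ideas. The martingale representation is the Clark–Ocone formula used in [15]. Conditioning one block earlier is familiar from stochastic sewing [19]. Completing a martingale to a Gaussian vector is an argument of Maurey, recorded in [8]. The wavelet construction of $Z$ follows [3], and the summation in Section 5 is the two-microlocal argument of [14].

## 2. Wavelet coefficients as martingales

Constants $c,C$ may change from line to line. In almost sure statements they may be random. We write $\|\cdot\|_p$ for the $L^p(\Omega)$ norm. Conditional covariances of $X$ are deterministic, and (A1), (A2) give
$$c(t-r)^{2H}\le v(r,t):=\operatorname{Var}_rX_t^1\le E(X^1_t-X^1_r)^2\le C(t-r)^{2H}.\tag{2.1}$$

If $F\ge0$ is progressively measurable and $E_aF_r\le\Theta\,(r-a)^{-Hd}$ for all $a<r$, then for every interval $I$,
$$\Big\|\int_IF_r\,dr\Big\|_p\le C_p\Theta|I|^{1-Hd}.\tag{2.2}$$
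To see this, write an integer power of the integral over ordered times and condition successively. By (2.1), the bound applies to $F_r=|f(X_r)|$ with $\Theta=C\int|f|$.

**The notation $\prec$.** For random variables $U$ attached to a level $n\ge0$, and deterministic $a>0$, write $U\prec a$ if $\|U\|_p\le C_{p,\epsilon}2^{\epsilon n}a$ for all $p<\infty$ and $\epsilon>0$, uniformly in all other parameters. Suppose there are at most $C2^{Cn}$ such variables at level $n$. Taking $p$ large shows that $\max|U|/a\prec1$. By Borel–Cantelli, for each $\epsilon>0$, almost surely $|U|<2^{\epsilon n}a$ with finitely many exceptions.

**Wavelets.** We use the real Meyer basis [21]. It is an orthonormal basis of $L^2(\mathbb R^d)$,
$$\psi_\lambda(x)=2^{jd/2}\psi^\iota(2^jx-k),\qquad\lambda=(j,k,\iota)\in\mathbb Z\times\mathbb Z^d\times\{1,\dots,2^d-1\}.$$
The $\psi^\iota$ are Schwartz functions, and $\hat\psi_\lambda$ is supported in $\mathcal A_j=\{c_02^j\le|\xi|\le C_02^j\}$. Put
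$$|\lambda|=j,\qquad x_\lambda=2^{-j}k,\qquad w_\lambda(y)=1+2^j|y-x_\lambda|,\qquad t_j=2^{-j/H}.$$
Define $\hat g_\lambda=\kappa^{-1/2}|\xi|^{1/(2H)}\hat\psi_\lambda$ and $\hat\phi_\lambda=\kappa^{1/2}|\xi|^{-1/(2H)}\hat\psi_\lambda$. For suitable Schwartz functions $g^\iota,\phi^\iota$,
$$g_\lambda(x)=2^{j(s+d)}g^\iota(2^jx-k),\qquad\phi_\lambda(x)=2^{-js}\phi^\iota(2^jx-k).$$
We can also write
$$g_\lambda(y)=\int G_\lambda(\xi)e^{\mathrm i\xi\cdot(y-x_\lambda)}d\xi,\qquad \operatorname{supp}G_\lambda\subset\mathcal A_j,\quad |G_\lambda|+2^j|\nabla G_\lambda|\le C2^{js}.\tag{2.3}$$

Let $c_\lambda(t)=\int_0^tg_\lambda(X_r)\,dr$. For $j\ge0$ define
$$b_\lambda(r)=\mathbf 1_{r\ge t_j}\int_r^1K(t,r)\,E_r\nabla g_\lambda(X_t)\,dt,\qquad M_\lambda(t)=\int_0^tb_\lambda(r)\cdot dW_r .$$

**Lemma 4.** *Let $j=|\lambda|\ge0$ and $n=|\mu|\ge0$.*

*(i) $\sup_t|c_\lambda(t)-M_\lambda(t)|\le C2^{-js}$, with $C$ deterministic.*

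*(ii) For each $N$, we have $|b_\lambda(r)|\le2^{jd/2}\,\Xi_{j,N}(r)\,w_\lambda(X_r)^{-N}$, where $\sup_{j,r}\|\Xi_{j,N}(r)\|_p<\infty$ for all $p<\infty$.*

*(iii) For $a<r$,*
$$\big|E_a[b_\lambda(r)\cdot b_\mu(r)]\big|\le C2^{-(j+n)d/2}\int_{\mathcal A_j}\int_{\mathcal A_n}e^{-c|\xi+\zeta|^2(r-a)^{2H}}d\zeta\,d\xi .$$

*Proof.* Let $P_v$ denote convolution with the $N(0,vI)$ density. Then $E_rg_\lambda(X_t)=P_{v(r,t)}g_\lambda(E_rX_t)$ for $r\le t$. Itô's formula in $r$ and the stochastic Fubini theorem give
$$M_\lambda(t)=E_tc_\lambda(1)-E_{t\wedge t_j}c_\lambda(1).$$
By (2.1) and (2.3),
$$|E_tc_\lambda(1)-c_\lambda(t)|\le C2^{j(s+d)}\int_0^\infty e^{-c(u/t_j)^{2H}}du\le C2^{-js}.$$
Also $|c_\lambda(t)|\le C2^{j(s+d)}t_j=C2^{-js}$ for $t\le t_j$. This proves (i).

For $r\ge t_j$, (A1) gives $|K(r+u,r)|\le Cu^{H-1/2}(1+u/t_j)^{1/2}$. Hence, for every $N$,
$$2^{j(s+d+1)}\int_0^{1-r}|K(r+u,r)|\,(1+u/t_j)^Ne^{-c(u/t_j)^{2H}}du\le C_N2^{jd/2}.\tag{2.4}$$
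Integration by parts in $\xi$ gives
$$|\nabla P_vg_\lambda(y)|\le C_N2^{j(s+d+1)}e^{-c4^jv}w_\lambda(y)^{-N}.$$
Moreover,
$$w_\lambda(E_rX_{r+u})^{-1}\le w_\lambda(X_r)^{-1}\big(1+2^j|E_rX_{r+u}-X_r|\big),$$
and $2^j\|E_rX_{r+u}-X_r\|_p\le C_p(u/t_j)^H$. Now (ii) follows from (2.4) and Minkowski's inequality.

For (iii), note that $\big|E_a[E_re^{\mathrm i\xi\cdot X_{r+u}}\,E_re^{\mathrm i\zeta\cdot X_{r+u'}}]\big|=e^{-V/2}$, where
$$V=|\xi|^2v(r,r+u)+|\zeta|^2v(r,r+u')+V',\qquad V'=\operatorname{Var}_a(\xi\cdot E_rX_{r+u}+\zeta\cdot E_rX_{r+u'}).$$
Comparing with $(\xi+\zeta)\cdot X_r$ gives $\sqrt{V'}\ge c|\xi+\zeta|(r-a)^H-C|\xi|u^H-C|\zeta|u'^H$. Therefore
$$V\ge c\big(|\xi|^2u^{2H}+|\zeta|^2u'^{2H}+|\xi+\zeta|^2(r-a)^{2H}\big).$$
Insert (2.3) into $b_\lambda\cdot b_\mu$ and integrate in $u,u'$ using (2.4). ∎

By (iii), $E_a|b_\lambda(r)|^2\le C(r-a)^{-Hd}$. So (2.2), the Burkholder–Davis–Gundy inequality and (i) give
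$$\big\|\sup_t|M_\lambda(t)|\big\|_p+\big\|\sup_t|c_\lambda(t)|\big\|_p\le C_p\qquad(|\lambda|\ge0).\tag{2.5}$$

Let $\Lambda=\{\lambda:\ j\ge0,\ |k|\le4^j\}$. This set has at most $C4^{jd}$ elements at level $j$.

**Lemma 5.** *Almost surely, $X$ has the local time $L_t=\sum_\lambda c_\lambda(t)\phi_\lambda$. The terms with $\lambda\notin\Lambda$ sum to a smooth function whose derivatives are locally bounded, uniformly in $t$. The derivatives $\partial^\alpha L_t(x)$ with $|\alpha|<s$ are jointly continuous. Finally, $L$ is bounded and is Hölder continuous in $x$ of order $s_0=\min(s,1)/2$, uniformly in $t$.*

*Proof.* We always have $\sum_{|\lambda|=j}|c_\lambda(t)|\le C2^{j(s+d)}$. So a level $j<0$ contributes $O(2^{jd})$ to each derivative. If $j\ge0$ and $|k|>4^j$, each derivative of $\phi_\lambda$ is $O(|k|^{-N})$ on compact sets, for every $N$. This proves the claim about $\lambda\notin\Lambda$.

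By (2.5), almost surely $\sup_t|c_\lambda(t)|\le C_\epsilon2^{\epsilon j}$ on $\Lambda$. The terms of $\Lambda$ at level $j$ therefore contribute $O(2^{j(|\alpha|-s+\epsilon)})$ to $\partial^\alpha L$. This gives the stated regularity on compact sets.

It remains to identify the sum. Let $\varphi\in C_c^\infty$. The series $\sum_\lambda\langle\varphi,\phi_\lambda\rangle g_\lambda$ converges absolutely in the supremum norm: a level $j<0$ contributes $O(2^{jd})$, and for $j\ge0$ the coefficients decay faster than any power of $2^j+|k|$. By the basis property, its difference from $\varphi$ has Fourier transform supported at the origin. The difference is thus a polynomial vanishing at infinity, so it is zero. Hence $\int_0^t\varphi(X_r)dr=\int\varphi L_t$.

In particular $L$ vanishes outside a compact set, so the local bounds on $L$ are global. ∎

Write $L_I(x)$, $M_\lambda(I)$ and $c_\lambda(I)$ for increments over a time interval $I$. Approximating the Dirac mass by Gaussian densities in (2.2) gives, for $a<\inf I$ in the second formula,
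$$\|L_I(x)\|_p\le C_p|I|^{1-Hd},\qquad E_aL_I(x)=\frac1{(2\pi)^d}\int_I\int E_ae^{\mathrm i\omega\cdot(X_r-x)}d\omega\,dr.\tag{2.6}$$

## 3. The brackets

**Proposition 6.** *There is $\gamma=\gamma(H,d,\theta)>0$ such that, for $0\le j=|\lambda|\le n=|\mu|$,*
$$\sup_{t\le1}\big|\langle M_\lambda,M_\mu\rangle_t-\mathbf 1_{\lambda=\mu}L_t(x_\lambda)\big|\prec2^{-2\gamma n}\,2^{-(n-j)d/2}\,w_\lambda(x_\mu)^{-d-1}.$$

*Proof.* Put $a_*=2^{-(n-j)d/2}$.

**Step 1: a bound without cancellation.** We have $w_\lambda(x_\mu)\le w_\lambda(y)w_\mu(y)$ for all $y$. So Lemma 4(ii) gives
$$|b_\lambda(r)||b_\mu(r)|\le2^{(j+n)d/2}\,\Xi(r)\,w_\lambda(x_\mu)^{-N}w_\mu(X_r)^{-d-1},$$
where $\Xi(r)$ has bounded moments of all orders. For $1<q\le2$, Hölder's inequality in $r$ and (2.2) give
$$\Big\|\int_I\Xi(r)\,w_\mu(X_r)^{-d-1}dr\Big\|_p\le C_{p,q}\big(2^{-nd}|I|^{1-Hd}\big)^{1/q}.$$
Taking $q$ close to $1$, we obtain, for every $N$,
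$$\int_I|b_\lambda||b_\mu|\,dr\prec|I|^{(1-Hd)/2}\,a_*\,w_\lambda(x_\mu)^{-N}.\tag{3.1}$$
Together with (2.6), this proves the proposition for bounded $n$. Assume from now on that $n$ is large.

Let $\tau=2^{-\lceil\rho n\rceil}$, where $0<\rho<1/(2H)$ will be chosen small. Put $I_i=[i\tau,(i+1)\tau]$ for $0\le i<1/\tau$, and
$$U_i=\int_{I_i}b_\lambda\cdot b_\mu\,dr-\mathbf 1_{\lambda=\mu}L_{I_i}(x_\lambda).$$
In Steps 2 and 3 we fix $i\ge1$, write $I=I_i$ and $a=(i-1)\tau$, and prove
$$\|E_aU_i\|_p\le C_p\tau^2a_*.\tag{3.2}$$

**Step 2: separated scales.** Fix $n_0$ with $C_02^{-n_0}\le c_0/2$. If $j\le n-n_0$, then $|\xi+\zeta|\ge c_02^{n-1}$ on $\mathcal A_j\times\mathcal A_n$. Lemma 4(iii) gives
$$|E_aU_i|\le C2^{nd}\exp(-c4^n\tau^{2H})\le C2^{nd}\exp(-c2^n),$$
which implies (3.2).

**Step 3: comparable scales.** Now let $n-j<n_0$, so that $a_*\ge c$. The martingale property, Lemma 4(i) and (2.5) give
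$$E_a\int_Ib_\lambda\cdot b_\mu\,dr=E_a[M_\lambda(I)M_\mu(I)]=E_a[c_\lambda(I)c_\mu(I)]+O_{L^p}(2^{-ns}).$$
We have $E_a[c_\lambda(I)c_\mu(I)]=J_{\lambda\mu}+J_{\mu\lambda}$, where
$$J_{\lambda\mu}=\int_Idr\int_0^{\sup I-r}du\ E_a[g_\lambda(X_r)g_\mu(X_{r+u})].$$
In this integral $\tau\le r-a\le2\tau$ and $u\le\tau$. Let $D=X_{r+u}-X_r$. By (2.3), with $\omega=\xi+\zeta$, the integrand is
$$\iint G_\lambda(\omega-\zeta)G_\mu(\zeta)\,e^{\mathrm i\zeta\cdot(x_\lambda-x_\mu)}\,\Phi\ d\omega\,d\zeta,\qquad\Phi=E_ae^{\mathrm i\omega\cdot(X_r-x_\lambda)+\mathrm i\zeta\cdot D}.$$

We first show that $D$ is almost independent of $\mathcal F_a$ and $X_r$. Put $\vartheta=\min(\theta/4,H/2)$. By (A2),
$$|\operatorname{Var}_aD^1-u^{2H}|\le Cu^{2H}(u/\tau)^\vartheta,\qquad\|E_aD\|_p\le C_pu^H(u/\tau)^\vartheta.$$
Let $a'=r-\sqrt{u\tau}\in[a,r]$. Then
$$\operatorname{Cov}_a(X_r^1,D^1)=\operatorname{Cov}_a(E_{a'}X_r^1,E_{a'}D^1)+\operatorname{Cov}_{a'}(X^1_r,D^1).$$
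By Cauchy–Schwarz and (A2), the first term is at most $C\tau^Hu^H(u/\tau)^{\theta/4}$ in absolute value. By (2.1), the second is at most $C(u\tau)^{H/2}u^H$. Hence
$$|\operatorname{Cov}_a(X^1_r,D^1)|\le C\tau^Hu^H(u/\tau)^\vartheta.$$

Set
$$V=\operatorname{Var}_a(\omega\cdot X_r+\zeta\cdot D),\qquad V_0=|\omega|^2v(a,r)+|\zeta|^2u^{2H}.$$
The preceding bounds give $|V-V_0|\le C(u/\tau)^\vartheta V_0$. Also $V\ge|\zeta|^2v(r,r+u)$ and $\sqrt V\ge c|\omega|\tau^H-C|\zeta|u^H$, so $V\ge cV_0$. Therefore
$$\|\Phi-\Phi_0\|_p\le C_p(u/\tau)^\vartheta e^{-cV_0},\qquad\text{where }\ \Phi_0=e^{-|\zeta|^2u^{2H}/2}\,E_ae^{\mathrm i\omega\cdot(X_r-x_\lambda)}.$$

We now make three replacements in $J_{\lambda\mu}$. Each error is bounded by inserting an extra factor into
$$\tau\int_0^\infty du\int_{\mathcal A_n}d\zeta\int d\omega\ 2^{2ns}e^{-c(|\omega|^2\tau^{2H}+|\zeta|^2u^{2H})}\le C\tau^{1-Hd}\,t_n2^{n(2s+d)}\le C .$$

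1. Replace $\Phi$ by $\Phi_0$. The factor is $(u/\tau)^\vartheta$, and the error is $O_{L^p}((t_n/\tau)^\vartheta)$.
2. Replace $G_\lambda(\omega-\zeta)$ by $G_\lambda(-\zeta)$. The factor is $2^{-n}|\omega|$, and the error is $O((t_n/\tau)^H)$.
3. Extend the $u$-integral to $(0,\infty)$. The set $\{r\in I:r+u>\sup I\}$ has length at most $u$. So the factor is $u/\tau$, and the error is $O(t_n/\tau)$.

The resulting integral factorizes. By (2.6), the integral in $(r,\omega)$ is $(2\pi)^dE_aL_I(x_\lambda)$. The integral in $(u,\zeta)$ is
$$\frac{\kappa}{2(2\pi)^{2d}}\int\overline{\hat g_\lambda}\,\hat g_\mu\,|\zeta|^{-1/H}d\zeta=\frac{\mathbf 1_{\lambda=\mu}}{2(2\pi)^d}.$$
Thus $J_{\lambda\mu}=\frac12\mathbf 1_{\lambda=\mu}E_aL_I(x_\lambda)+O_{L^p}((t_n/\tau)^\vartheta)$. The same holds for $J_{\mu\lambda}$, since we used only that the two scales are comparable. Consequently
$$\|E_aU_i\|_p\le C_p\big(2^{-ns}+(t_n/\tau)^\vartheta\big).$$
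This is at most $C_p\tau^2$ if $\rho=\rho(H,d,\theta)$ is small enough, which proves (3.2).

**Step 4: summation.** Let $\bar U_i$ be the total variation on $I_i$ of $\langle M_\lambda,M_\mu\rangle_t-\mathbf 1_{\lambda=\mu}L_t(x_\lambda)$. By (3.1) and (2.6),
$$\max_i\bar U_i\prec\tau^{(1-Hd)/2}a_*,\qquad\sum_i\bar U_i\prec a_*.$$
Hence $(\sum_iU_i^2)^{1/2}\prec\tau^{(1-Hd)/4}a_*$. By (3.2), $\sum_{i\ge1}\|E_{(i-1)\tau}U_i\|_p\le C_p\tau a_*$.

For $i\ge 1$ of a fixed parity, the variables $U_i-E_{(i-1)\tau}U_i$ are martingale differences. Apply Burkholder's maximal inequality to each parity, and bound the first block and the last incomplete block by $\max_i\bar U_i$. This gives
$$\sup_t\big|\langle M_\lambda,M_\mu\rangle_t-\mathbf 1_{\lambda=\mu}L_t(x_\lambda)\big|\prec\tau^{(1-Hd)/4}a_*.$$
By (3.1) and (2.6), the left side is also $\prec a_*w_\lambda(x_\mu)^{-2d-2}$. The geometric mean of the two bounds proves the proposition with $\gamma=\rho(1-Hd)/16$. ∎

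## 4. Coupling with independent Brownian motions

Any family $(\beta_\lambda)$ of standard Brownian motions satisfies, almost surely and for every $A$,
$$|\beta_\lambda(\ell)-\beta_\lambda(\ell')|\le C_A\log(2+|j|+|k|)\,|\ell-\ell'|^{1/3}\qquad(\ell,\ell'\le A).\tag{4.1}$$
This follows from the Gaussian tail of the Hölder norm and Borel–Cantelli.

**Proposition 7.** *On an extension of the probability space there are independent standard Brownian motions $(\beta_\lambda)$ such that, for some $\delta_1=\delta_1(H,d,\theta)>0$, almost surely*
$$\sup_{t\le1}\big|c_\lambda(t)-\beta_\lambda(L_t(x_\lambda))\big|\le C2^{-\delta_1|\lambda|}\qquad(\lambda\in\Lambda).$$

*Proof.* **Step 1: stopping.** For distinct $\lambda,\mu\in\Lambda$ with $j=|\lambda|\le n=|\mu|$, put
$$q_{\lambda\mu}=q_{\mu\lambda}=2^{-\gamma n}2^{-(n-j)d/2}w_\lambda(x_\mu)^{-d-1}.$$
Stop $M_\mu$ when $|\langle M_\lambda,M_\mu\rangle|$ first reaches $q_{\lambda\mu}$ for one of the finitely many $\lambda\in\Lambda\setminus\{\mu\}$ with $|\lambda|\le|\mu|$. After time $1$, continue each martingale by a new independent Brownian motion. Call the result $\tilde M_\mu$. Then
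$$|\langle\tilde M_\lambda,\tilde M_\mu\rangle_t|\le q_{\lambda\mu}\qquad\text{for all }t\ge0\text{ and }\lambda\ne\mu.$$
By Proposition 6, almost surely $\tilde M_\mu=M_\mu$ on $[0,1]$ for all but finitely many $\mu$. By the Dambis–Dubins–Schwarz theorem, $\tilde M_\lambda=B_\lambda(\langle\tilde M_\lambda\rangle)$ for Brownian motions $B_\lambda$. These need not be independent.

**Step 2: an operator bound.** Let $\eta_j=2^{-\gamma j/8}$. Consider pairs $\nu=(\lambda,i)$ with $\lambda\in\Lambda$, $j=|\lambda|$ and $1\le i\le\lceil\eta_j^{-2}\rceil$. Define
$$N_\nu(t)=\eta_j^{-1/2}\int_0^t\mathbf 1\{(i-1)\eta_j<\langle\tilde M_\lambda\rangle_r\le i\eta_j\}\,d\tilde M_\lambda(r).$$
Then $N_\nu(\infty)=\eta_j^{-1/2}\big(B_\lambda(i\eta_j)-B_\lambda((i-1)\eta_j)\big)$.

Let $Q_{\nu\nu'}=\langle N_\nu,N_{\nu'}\rangle_\infty$, where $\nu'=(\mu,i')$ and $n=|\mu|$ is now arbitrary. If $\lambda=\mu$, then $Q_{\nu\nu'}=\mathbf 1_{i=i'}$. If $\lambda\neq\mu$, the two indicators both equal one on a single time interval, so
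$$|Q_{\nu\nu'}|\le2q_{\lambda\mu}/\eta_{j\vee n}.$$

For $n\ge j$ we have $\sum_{|\mu|=n}w_\lambda(x_\mu)^{-d-1}\le C2^{(n-j)d}$. For $n<j$ we have $\sum_{|\mu|=n}w_\mu(x_\lambda)^{-d-1}\le C$. In both cases,
$$\sum_{|\mu|=n,\ \mu\ne\lambda}q_{\lambda\mu}2^{(j-n)d/2}\le C2^{-\gamma(j\vee n)}=C\eta_{j\vee n}^8 .$$
There are at most $2\eta_n^{-2}$ values of $i'$ for each $\mu$. Hence, with a deterministic constant $C_1$,
$$\sum_{\nu'\ne\nu}|Q_{\nu\nu'}|2^{(j-n)d/2}\le C\sum_{n\ge0}\eta^5_{j\vee n}\le C_1\eta_j^4 .$$
Now use $2|z_\nu z_{\nu'}|\le2^{(j-n)d/2}z_\nu^2+2^{(n-j)d/2}z_{\nu'}^2$. For every finitely supported $z$ we obtain
$$0\le z^{\mathsf T}Qz\le\sum_\nu(1+C_1\eta_j^4)z_\nu^2 .$$
Put $N'_\nu=(1+C_1\eta_j^4)^{-1/2}N_\nu$. The terminal bracket matrix $Q'$ of these martingales satisfies $0\le Q'\le \mathrm{Id}$ on $\ell^2$.

**Step 3: Gaussian completion.** Let $S=(\mathrm{Id}-Q')^{1/2}$. Its entries are measurable, because $S$ is a norm limit of polynomials in $Q'$. Take i.i.d. standard normals $(\mathcal N_\nu)$, independent of everything so far, and put
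$$\chi_\nu=N'_\nu(\infty)+\sum_{\nu'}S_{\nu\nu'}\mathcal N_{\nu'} .$$
Given the martingales, the added terms are centred Gaussian with covariance $\mathrm{Id}-Q'$. So for finitely supported $z$,
$$Ee^{\mathrm iz\cdot\chi}=e^{-|z|^2/2}\,E\exp\Big(\mathrm iz\cdot N'(\infty)+\tfrac12\langle z\cdot N'\rangle_\infty\Big)=e^{-|z|^2/2}.$$
The last equality holds because the exponential is the terminal value of a bounded martingale starting at $1$. Thus the $\chi_\nu$ are i.i.d. standard normal. Since $1-Q'_{\nu\nu}\le C_1\eta_j^4$, we also have
$$\|\chi_\nu-N_\nu(\infty)\|_p\le C_p\eta_j^2 .$$

**Step 4: the Brownian motions.** For $\lambda\in\Lambda$ and $i\le\lceil\eta_j^{-2}\rceil$, set $\beta_\lambda(i\eta_j)=\eta_j^{1/2}\sum_{i'\le i}\chi_{(\lambda,i')}$. Interpolate by independent Brownian bridges and continue by independent Brownian motions. For $\lambda\notin\Lambda$, take new independent Brownian motions. The resulting $\beta_\lambda$ are independent standard Brownian motions.

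The largest difference between $B_\lambda$ and $\beta_\lambda$ at the grid points has $L^p$ norm at most $C_p\eta_j^{1/2}\eta_j^{-2}\eta_j^2$. Both processes are Brownian motions, so their oscillations between grid points are $\prec\eta_j^{1/2}$. Hence
$$\sup_{\ell\le1/\eta_j}|B_\lambda(\ell)-\beta_\lambda(\ell)|\prec\eta_j^{1/2}.$$

Almost surely, the following hold for all but finitely many $\lambda\in\Lambda$:

* the last supremum is at most $\eta_j^{1/3}$;
* $M_\lambda=B_\lambda(\langle M_\lambda\rangle)$ on $[0,1]$;
* $\sup_t|\langle M_\lambda\rangle_t-L_t(x_\lambda)|\le2^{-\gamma j}$;
* $\langle M_\lambda\rangle_1\le1+\sup L\le1/\eta_j$.

With Lemma 4(i) and (4.1), they give
$$\sup_t|c_\lambda(t)-\beta_\lambda(L_t(x_\lambda))|\le C2^{-js}+\eta_j^{1/3}+C(j+1)2^{-\gamma j/3}.\qquad∎$$

## 5. Proof of Theorem 1

Let $T\phi_\lambda$ be the Taylor polynomial of $\phi_\lambda$ at $0$ of degree $m-1$. Define
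$$Z_+(\ell,\cdot)=\sum_{|\lambda|\ge0}\beta_\lambda(\ell)\phi_\lambda,\qquad Z(\ell,\cdot)=Z_+(\ell,\cdot)+\sum_{|\lambda|<0}\beta_\lambda(\ell)(\phi_\lambda-T\phi_\lambda).$$
By (4.1), the first series converges locally uniformly, together with its $x$-derivatives of order less than $s$. Since $m>s$, the second converges locally uniformly together with all its $x$-derivatives. Parseval's identity gives (1.3), so $Z$ is a fractional sheet.

The terms with $\lambda\notin\Lambda$ are smooth in $x$. For $L$ this is Lemma 5, and for $Z_+$ it follows in the same way from (4.1). By Taylor's formula, they contribute a polynomial and an error $O(|h|^m)$. It remains to consider
$$F=\sum_{j\ge0}F_j,\qquad F_j=\sum_{\lambda\in\Lambda,\ |\lambda|=j}\big(c_\lambda(t)-\beta_\lambda(L_t(x))\big)\phi_\lambda .$$

Choose $0<\delta<\min(\delta_1,\,s_0/6,\,m-s)$. By (4.1) and Lemma 5, for $\lambda\in\Lambda$,
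$$|\beta_\lambda(L_t(x_\lambda))-\beta_\lambda(L_t(x))|\le C(j+1)|x-x_\lambda|^{2\delta}.$$
Together with Proposition 7, this gives, for all $t$ and $x$,
$$|c_\lambda(t)-\beta_\lambda(L_t(x))|\le C2^{-\delta j}w_\lambda(x)^{2\delta}.\tag{5.1}$$
The rapid decay of the $\phi^\iota$ then yields
$$|\partial^\alpha F_j(x+h)|\le C2^{j(|\alpha|-s-\delta)}(1+2^j|h|)^{2\delta}\qquad(|\alpha|\le m).$$

Let $P_j(h)$ be the Taylor polynomial of $F_j(x+h)$ of degree $m-1$. Since $m-1<s+\delta$, the sum $\sum_jP_j$ converges and has bounded coefficients. The levels with $2^j|h|\le1$ satisfy
$$\sum_{2^j|h|\le1}|F_j(x+h)-P_j(h)|\le C\sum_{2^j|h|\le1}|h|^m2^{j(m-s-\delta)}\le C|h|^{s+\delta}.$$
The other levels satisfy
$$\sum_{2^j|h|>1}\big(|F_j(x+h)|+|P_j(h)|\big)\le C\sum_{2^j|h|>1}2^{-j(s+\delta)}\big((2^j|h|)^{2\delta}+(2^j|h|)^{m-1}\big)\le C|h|^{s+\delta},$$
because $\delta<s$. This proves Theorem 1. The proof also shows that the same estimate holds with $Z_+$ in place of $Z$. ∎

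## 6. Proof of Theorem 2

Put $\mathcal Y(\ell,x,h)=\sigma^{-1}\Delta_h^mZ(\ell,x)$. By Theorem 1, uniformly in $t$ and locally uniformly in $x$,
$$\Delta^m_hL_t(x)=\sigma\,\mathcal Y(L_t(x),x,h)+O(|h|^{s+\delta}).\tag{6.1}$$
By (1.3), $\mathcal Y$ is stationary in $x$, is self-similar of index $s$ in $(x,h)$, has Brownian increments in $\ell$, and has variance $\ell|h|^{2s}$.

Let $\varrho(x,a)$ be the correlation of $\mathcal Y(1,0,e_1)$ and $\mathcal Y(1,x,ae_1)$. For some $c>0$,
$$|\varrho(x,1)|\le C(1+|x|)^{-c},\qquad|\varrho(0,a)|\le Ca^c\quad(0<a\le1).\tag{6.2}$$
For the first bound, smoothly cut the region $|\xi|\le|x|^{-1/2}$ out of (1.3) and integrate by parts once on the rest. This gives $O(|x|^{-(m-s)}+|x|^{-1/2})$. For the second, use $|e^{\mathrm ia\xi_1}-1|^m\le C(a|\xi|)^{s+c}$ with $c<\min(s,m-s)$.

**Parts (a) and (b).** We use two standard Gaussian facts.

First, by the Borell–TIS inequality and scaling, for every $\eta>0$,
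$$P\Big(\sup_{\ell\le\ell_1,\ |x-x_0|\le\varepsilon,\ |h|\le\varepsilon}|\mathcal Y(\ell,x,h)|>u\,\varepsilon^s\sqrt{\ell_1}\Big)\le C_\eta e^{-u^2/(2+\eta)}.\tag{6.3}$$

Second, fix $\eta>0$ and consider $n$ jointly Gaussian standard variables whose pairwise correlations are small enough in terms of $\eta$. Their maximum exceeds $(1-\eta)\sqrt{2\log n}$ with probability $1-O(n^{-c})$. This follows from Slepian's comparison with equicorrelated variables.

Let $\omega(\varepsilon)=\varepsilon^s\sqrt{2d\log(1/\varepsilon)}$. For a fixed cube $\mathcal C$ and fixed $\ell_0,\ell_1$, we claim that almost surely
$$\limsup_{\varepsilon\to0}\sup_{\ell\le\ell_1,\,x\in\mathcal C,\,|h|\le\varepsilon}\frac{|\mathcal Y(\ell,x,h)|}{\omega(\varepsilon)}\le\sqrt{\ell_1},\qquad\liminf_{\varepsilon\to0}\sup_{x\in\mathcal C,\,|h|\le\varepsilon}\frac{|\mathcal Y(\ell_0,x,h)|}{\omega(\varepsilon)}\ge\sqrt{\ell_0}.\tag{6.4}$$
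For the upper bound, cover $\mathcal C$ by $O(\varepsilon^{-d})$ balls and use (6.3). For the lower bound, take $h=\varepsilon e_1$ and $x$ in a grid of spacing $R\varepsilon$. By (6.2), the second fact applies when $R$ is large. In both cases the exceptional probabilities are summable along $\varepsilon=q^i$, for any $q\in(0,1)$. Monotonicity of the suprema in $\varepsilon$, followed by $q\uparrow1$, gives (6.4).

The upper bound also applies to $\mathcal Y(\ell_0+\ell,\cdot,\cdot)-\mathcal Y(\ell_0,\cdot,\cdot)$. Take all these statements simultaneously for rational cubes and rational $\ell_0,\ell_1$. With (6.1), they give the upper bound in (a). On a rational cube where $\ell_0\le L_t\le\ell_1$, they give the lower bound $\sigma(\sqrt{\ell_0}-\sqrt{\ell_1-\ell_0})$. Taking small subcubes near a maximum point of $L_t$ on $\mathcal C$ proves (a).

For (b), replace $\mathcal C$ by $\{x\}$ and $\omega(\varepsilon)$ by $\varepsilon^s\sqrt{2\log\log(1/\varepsilon)}$. The upper bound in (6.4) again follows from (6.3) along $\varepsilon=q^i$. The lower bound holds with $\limsup$ in place of $\liminf$. To see this, take $q$ small and apply the second fact to the standardized variables $\mathcal Y(\ell_0,x,q^ie_1)$, $n<i\le2n$, with $n$ running through the powers of $2$. Approximating $L_t(x)$ by rational $\ell_0,\ell_1$ as before proves (b).

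**Part (c).** Let $\varepsilon=2^{-n}$. The processes $B_x(\ell)=\varepsilon^{-s}\mathcal Y(\ell,x,\varepsilon e_1)$ are Brownian motions with correlations $\varrho((x-x')/\varepsilon,1)$. For a square-integrable functional $\Psi$ of a Brownian path $B$, the Wiener chaos expansion gives
$$|\operatorname{Cov}(\Psi(B_x),\Psi(B_{x'}))|\le|\varrho((x-x')/\varepsilon,1)|\operatorname{Var}\Psi(B).$$
By (6.2), the average $\varepsilon^d\sum_{x\in\varepsilon\mathbb Z^d\cap\mathcal C}\Psi(B_x)$ has variance $O(\varepsilon^c)$. It therefore converges almost surely to $|\mathcal C|\,E\Psi(B)$.

Apply this, for all rational cubes $\mathcal C$, rational intervals $J$ and rational $\eta>0$, to
$$\Psi^+=\big(\sup_J|B|+\eta\big)^p,\qquad\Psi^-=\big(\inf_J|B|-\eta\big)_+^p.$$
If $L_t(\mathcal C)\subset J$, then (6.1) shows that for large $n$ and all $x\in\mathcal C$,
$$\Psi^-(B_x)\le\big|\sigma^{-1}\varepsilon^{-s}\Delta^m_{\varepsilon e_1}L_t(x)\big|^p\le\Psi^+(B_x).$$
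As $|J|,\eta\to0$, the differences $E\Psi^\pm-\ell^{p/2}E|\mathcal N|^p$ tend to zero, uniformly for $\ell\in J$ and $J$ in a bounded set. Partitioning a bounded neighbourhood of the support of $L$ into small cubes proves (c).

**Part (d).** Suppose that $\ell=L_t(x)>0$ and $L_t(x+h)-P(h)=o(|h|^s)$. We may assume $\deg P\le s$, so that the difference is $O(|h|^s)$ for all $h$. Let $\lambda_j=(j,\lfloor2^jx\rfloor,1)$. Since $g_{\lambda_j}$ annihilates polynomials, rescaling and dominated convergence give
$$c_{\lambda_j}(t)=\int g_{\lambda_j}(x+h)\big(L_t(x+h)-P(h)\big)dh\to0.$$
By (5.1), $\beta_{\lambda_j}(\ell)\to0$.

Take an integer $A$ with $|x|\le A$ and $1/A<\ell<A$, and let $\eta>0$. By (4.1), for all large $n$ there is $\ell'\in2^{-n}\mathbb Z\cap[1/A,A]$ with
$$|\beta_{\lambda_j}(\ell')|\le\eta\qquad\text{for all }n\le j<2n.$$
There are $O(2^n)$ choices of $\ell'$ and $O(2^{2nd})$ choices of $(\lambda_j)_{n\le j<2n}$. By independence, the probability that some choice satisfies these inequalities is at most $C2^{(2d+1)n}(\eta\sqrt A)^n$. This is summable when $\eta$ is small. Borel–Cantelli, applied for each $A$, proves (d). ∎

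## 7. Proof of Theorem 3

Write $\mathcal RG(z)=G(x+z)-\sum_{|\alpha|<s}\partial^\alpha G(x)z^\alpha/\alpha!$. Then $A_\varepsilon(t)=\int\mathcal RL_t(\varepsilon y)f(dy)$. Define
$$S_\varepsilon(\ell)=\int\mathcal R[Z_+(\ell,\cdot)](\varepsilon y)\,f(dy)=\sum_{|\lambda|\ge0}a^\varepsilon_\lambda\beta_\lambda(\ell),\qquad a_\lambda^\varepsilon=\int\mathcal R\phi_\lambda(\varepsilon y)f(dy).$$
The interchange of sum and integral is justified by
$$\sum_{|\lambda|\ge0}|\mathcal R\phi_\lambda(z)|\le C(1+|z|^s).\tag{7.1}$$

**Reduction to $S_\varepsilon$.** By Theorem 1 for $Z_+$, uniformly in $t$ and $|z|\le1$,
$$\mathcal RL_t(z)-\mathcal R[Z_+(L_t(x),\cdot)](z)=P^s_t(z)+O(|z|^{s+\delta}).$$
Here $P^s_t$ is a homogeneous polynomial of degree $s$ with bounded coefficients, and $P_t^s=0$ if $s\notin\mathbb N$.

For $|z|>1$, almost surely $|\mathcal RL_t(z)|+|P^s_t(z)|\le C|z|^s$. By (7.1), also $E\sup_{\ell\le A}|\mathcal R[Z_+(\ell,\cdot)](z)|\le C_A|z|^s$ for every $A$. Since $\int|y|^s\min(1,|\varepsilon y|^\delta)\,|f|(dy)\to0$, it follows that
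$$\sup_t\Big|\varepsilon^{-s}\big(A_\varepsilon(t)-S_\varepsilon(L_t(x))\big)-\int P_t^s\,df\Big|\to0\quad\text{in probability}.$$
In case (i), $\int P^s_t\,df=0$. In case (ii), this integral is bounded and $\varepsilon^s/r_\varepsilon\to0$. So it suffices to treat $S_\varepsilon(L_t(x))/r_\varepsilon$.

**The variance.** The process $S_\varepsilon$ is a Brownian motion with variance parameter $\sum_\lambda(a^\varepsilon_\lambda)^2$, and
$$a_\lambda^\varepsilon=\frac{\kappa^{1/2}}{(2\pi)^d}\int\hat\psi_\lambda(\xi)\,|\xi|^{-1/(2H)}e^{\mathrm i\xi\cdot x}F_f(\varepsilon\xi)\,d\xi.$$
The closed span of $\{\psi_\lambda:|\lambda|\ge0\}$ contains all $L^2$ functions with spectrum in $\{|\xi|>C_0\}$. All its elements have spectrum in $\{|\xi|\ge c_0\}$. Hence
$$\Sigma(C_0\varepsilon)\le\varepsilon^{-2s}\sum_\lambda(a_\lambda^\varepsilon)^2\le\Sigma(c_0\varepsilon),\qquad\Sigma(a)=\frac\kappa{(2\pi)^d}\int_{|\xi|>a}|F_f(\xi)|^2|\xi|^{-d-2s}d\xi .$$
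The integral converges at infinity, because $|F_f(\xi)|\le C(1+|\xi|)^{\lceil s\rceil-1}$.

If $s\notin\mathbb N$, Minkowski's inequality and scaling give $\Sigma(0)^{1/2}\le C\int|y|^s|f|(dy)<\infty$. If $s\in\mathbb N$, then as $\xi\to0$,
$$F_f(\xi)=\frac{\mathrm i^s}{s!}\int(\xi\cdot y)^sf(dy)+o(|\xi|^s).$$
Under the additional assumptions of case (i), this improves to $F_f(\xi)=O(|\xi|^{\min(s',s+1)})$. In every case we conclude that $r_\varepsilon^{-2}\sum_\lambda(a_\lambda^\varepsilon)^2\to\sigma_f^2$.

**Stability.** Fix $\lambda$. We have $|\mathcal R\phi_\lambda(z)|\le C_\lambda|z|^s$. Moreover, $\varepsilon^{-s}\mathcal R\phi_\lambda(\varepsilon y)$ tends to zero if $s\notin\mathbb N$, and to a homogeneous polynomial of degree $s$ otherwise. By dominated convergence, $a_\lambda^\varepsilon/r_\varepsilon\to0$ in every case.

Thus $S_\varepsilon/r_\varepsilon$ converges in law to $\sigma_fB$ and is asymptotically independent of each finite set of the $\beta_\lambda$. For an integrable random variable $V$, approximate $E[V\mid(\beta_\lambda)]$ in $L^1$ by functions of finitely many $\beta_\lambda$. This shows that
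$$E[V\,\Psi(S_\varepsilon/r_\varepsilon)]\to EV\cdot E\Psi(\sigma_fB)$$
for every bounded continuous $\Psi$ on $C[0,\infty)$. This is stable convergence to an independent Brownian motion. Composition with $t\mapsto L_t(x)$ is a continuous operation, and the theorem follows. ∎

## 8. Other self-similar processes

**Proposition 8.** *Let $X^1$ be a continuous centred $H$-self-similar Gaussian process, and let $U(v)=e^{-Hv}X^1(e^v)$. Suppose that $EU(0)U(v)=\frac1{2\pi}\int e^{\mathrm i\omega v}\mathsf f(\omega)\,d\omega$, where $\mathsf f$ is real-analytic and, as $|\omega|\to\infty$,*
$$\mathsf f(\omega)=A_H|\omega|^{-1-2H}\big(1+O(|\omega|^{-1})\big),\qquad A_H=\Gamma(2H+1)\sin\pi H.$$
*Then a vector of $d$ independent copies of $X^1$ has a realization satisfying (A1) and (A2).*

*Proof.* **A causal representation.** Let
$$k_0(v)=\frac{A_H^{1/2}}{\Gamma(H+1/2)}\,v^{H-1/2}e^{-v}\mathbf 1_{v>0},\qquad\mathsf f_0=|\hat k_0|^2=A_H(1+\omega^2)^{-H-1/2}.$$
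The function $\mathsf f$ has finitely many zeros, each of finite order. So $\frac12\log(\mathsf f/\mathsf f_0)$ is even, bounded above and square integrable. It is therefore the real part of the boundary values of a function $G$ in the Hardy space $H^2$ of the lower half-plane, with $G(-\omega)=\overline{G(\omega)}$.

Since $\operatorname{Re}G$ is bounded above, $|e^G-1|\le C|G|$. By the Paley–Wiener theorem, $e^G-1=\hat k_1$ for a real $k_1\in L^2(\mathbb R_+)$. The kernel $k=k_0+k_0*k_1$ satisfies $|\hat k|^2=\mathsf f$. Thus $U(v)=\int_{-\infty}^vk(v-w)\,d\tilde W_w$ in law, for a two-sided Brownian motion $\tilde W$. This gives the required representation with $Y=0$ and
$$K(t,r)=t^Hr^{-1/2}k(\log(t/r)).$$

**Condition (A1).** By Cauchy–Schwarz, $|k_0*k_1(v)|\le C\min(v^H,1)$. So $k(v)\sim cv^{H-1/2}$ at $0$, and $k$ is bounded away from $v=0$. This gives the bound on $K$. The variance bound follows from $\operatorname{Var}_rX_t^1=t^{2H}\int_0^{\log(t/r)}k^2$.

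**Condition (A2).** By scaling, take $t=1$. The case $r\le1/2$ is trivial. For $r>1/2$, put $h=\log(1/r)=(1-r)(1+O(1-r))$ and $\theta=\min(1/2,1-H)$. Let $U_0$ be the moving average with kernel $k_0$. The increment of $U-U_0$ over a step $h$ has variance at most
$$C\sup_\omega|e^{\mathrm i\omega h}-1|^2\mathsf f_0(\omega)\le Ch^{2H+2\theta}.$$
Hence $X^1_1-X^1_r=U_0(0)-U_0(-h)+O_{L^2}(h^{H+\theta})$.

The function $\omega^2\big|\mathsf f_0-A_H|\omega|^{-1-2H}\big|$ is integrable, so $E(U_0(0)-U_0(-h))^2=h^{2H}+O(h^2)$. Finally, since $\log(r/a)\ge r-a$,
$$E\big(E_a[U_0(0)-U_0(-h)]\big)^2=\int_{\log(r/a)}^\infty\big(k_0(v+h)-k_0(v)\big)^2dv\le C\min\{h^{2H},\,h^2(r-a)^{2H-2}\}.$$
These estimates give (A2). ∎

For sub-fractional Brownian motion,
$$EU(0)U(v)=2\cosh(Hv)-\tfrac12\big(2\cosh\tfrac v2\big)^{2H}-\tfrac12\big|2\sinh\tfrac v2\big|^{2H}.$$
For bifractional Brownian motion with parameters $H_0\in(0,1)$ and $K_0\in(0,1]$, multiplied by $2^{(K_0-1)/2}$, we have $H=H_0K_0$ and
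$$EU(0)U(v)=\tfrac12(2\cosh H_0v)^{K_0}-\tfrac12\big|2\sinh\tfrac v2\big|^{2H}.$$
Both covariances are smooth away from $0$ and decay exponentially together with all their derivatives. In particular $\mathsf f$ is real-analytic. Near $0$, each is the sum of $-\frac12|v|^{2H}$, a smooth function, and $|v|^{2H+2}$ times a smooth function. Away from the origin, the Fourier transform of $-\frac12|v|^{2H}$ is $A_H|\omega|^{-1-2H}$. Hence $\mathsf f(\omega)=A_H|\omega|^{-1-2H}+O(|\omega|^{-3-2H})$, and Theorems 1–3 hold for both processes.
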